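\documentclass[12pt,a4paper]{article}
\usepackage[hmarginratio=1:1,bmargin=1.3in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{hypo}{\topsep}{\topsep}{\itshape}{1.5ex}{\bfseries}{)}{8pt}{}
\theoremstyle{hypo}
\newtheorem{hypo}[theorem]{(H}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}

\begin{document}

\title{\textbf{Cyclic algebras generate the $p$-torsion of the Brauer group in positive characteristic}}
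\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

{\footnotesize
\textbf{Résumé.} Albert a demandé si la $n$-torsion du groupe de Brauer d'un corps est engendrée par des algèbres cycliques de degré divisant $n$. Nous répondons par l'affirmative, pour tout $n$ premier, sur tous les corps de caractéristique positive, sans hypothèse sur les racines de l'unité. Sur ces corps, toute algèbre simple centrale d'exposant sans facteur carré est donc déployée par une extension abélienne. Il en résulte aussi qu'un corps dont le groupe multiplicatif est divisible a un groupe de Brauer nul.

\bigskip
\textbf{Abstract.} Albert asked whether the $n$-torsion of the Brauer group of a field is generated by cyclic algebras of degree dividing $n$. We answer this affirmatively, for every prime $n$, over all fields of positive characteristic, with no assumption on roots of unity. Over such fields, every central simple algebra of squarefree exponent therefore has an abelian splitting field. It also follows that a field with divisible multiplicative group has trivial Brauer group.
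\par}

\section{Introduction}

\subsection{Context and motivation}

In 1936, Albert asked whether the group ${}_n\Br(F)$ is generated, for any field $F$, by cyclic algebras of degree dividing $n$ (page 126 of \cite{Alb}; see section 3 of \cite{ABGV}). Two weaker questions open Amitsur's list \cite{Ami}: does every central simple algebra have an abelian splitting field, and do cyclic algebras generate the Brauer group? Albert's question has a classical positive answer when $n$ is a power of the characteristic. The theorem of Merkurjev and Suslin \cite{MS} answers it when $F$ contains a primitive $n$-th root of unity.

Much less is known without roots of unity, even when $n$ is a prime $p$. Put $E=F(\mu_p)$. Merkurjev \cite{Mer} showed that ${}_p\Br(F)$ is generated by algebras of degree $p$, and by cyclic ones if $[E:F]\leq 3$. In that range $K_2(E)$ is generated by symbols with one entry in $F$, and these have cyclic corestriction. Merkurjev's framework was extended to prime powers in \cite{Mer2} and by Vishne in \cite{Vis}. Another approach is to prove that individual algebras of small degree are cyclic. Matzri \cite{Mat} settled the case $p=5$ in this way, and Belmans and Van den Bergh \cite{BV} have now shown that all division algebras of degree $5$ are cyclic. These methods require a bound on $[E:F]$ or on $p$.

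Here we remove both bounds for fields of positive characteristic. As in Merkurjev's work, we study $K_2(E)$ modulo the symbols with an entry in $F$. We write $E=F(\theta)$ and use the filtration of Bass and Tate \cite{BT} by the degree in $\theta$. The difficulty is that irreducible polynomials of degree up to $[E:F]/2$ contribute. To deal with them, we use the fact that $\theta$ lies in a finite field: applying a suitable power of Frobenius to the coefficients of a polynomial raises its value at $\theta$ to a power. We show that the resulting relations confine the contribution of a polynomial $P$ to the valuations at which $P$ reduces to an irreducible polynomial with coefficients in a finite field. What remains along these valuations is a symbol on a constant extension of smaller degree, and an induction becomes possible.

The method gives nothing in characteristic $0$. For a higher power $n$ of $p$, it applies only when $p$ does not divide $[F(\mu_n):F]$.

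\subsection{Organization of the article and statements of the main theorems}

The article has six sections. The main result is obtained in the last one.

\begin{theorem}[Theorem \ref{brauer}]
Let $F$ be a field of positive characteristic and $p$ a prime number.
\begin{itemize}
\item[(i)] The group ${}_p\Br(F)$ is generated by cyclic algebras of degree $p$.
\item[(ii)] Suppose that $p\neq\mathrm{char}(F)$, and let $n$ be a power of $p$ such that $[F(\mu_n):F]$ is prime to $p$. Then ${}_n\Br(F)$ is generated by cyclic algebras of degree dividing $n$.
\end{itemize}
\end{theorem}

The same section contains the following consequences. The third answers a question of Mahdavi-Hezavehi (see section 3 of \cite{ABGV}), for which only the case of positive characteristic was at issue.

\begin{theorem}[Corollary \ref{applications}]\label{intro-app}\leavevmode
\begin{itemize}
\item[(i)] Over a field of positive characteristic, every central simple algebra of squarefree exponent $e$ is split by a finite abelian extension of exponent dividing $e$.
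\item[(ii)] If $F$ has positive characteristic and ${}_p\Br(F)\neq0$, then $F$ has a cyclic extension of degree $p$, and $F^\times\neq F^{\times p}$.
\item[(iii)] A field whose multiplicative group is divisible has trivial Brauer group.
\end{itemize}
\end{theorem}

Sections 1 to 5 prove the vanishing theorem on which these results rest.

\begin{theorem}[Theorem \ref{vanishing}]\label{main}
Let $p\neq q$ be primes, $n$ a power of $p$, and $m_0$ the order of $q$ modulo $p$. Let $F$ be a perfect field of characteristic $q$ in which the algebraic closure $k$ of $\FF_q$ is finite. Let $k'/k$ be an extension of degree $m\leq m_0$, put $E=F\otimes_kk'$, and let $\sigma$ be the $F$-automorphism of $E$ inducing $x\mapsto x^{\#k}$ on $k'$. Let $s$ be a Steinberg symbol on $E$, with values in a group $M$ killed by $n$, such that
\[
s(F^\times,E^\times)=0\qquad\text{and}\qquad s(\sigma x,\sigma y)=\#k\cdot s(x,y)\quad(x,y\in E^\times).
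\]
Then $s=0$.
\end{theorem}

Section 1 attaches a homomorphism $\phi_P$ to each irreducible polynomial $P$ of the first degree in which $s$ could be nonzero. Section 2 produces transvections that leave $\phi_P$ invariant, and section 3 deduces that $\phi_P$ is supported on an explicit set of valuations. Section 4 studies how $\phi_P$ varies with $P$. The induction is completed in section 5.

\subsection{Notation}

\textbf{Framework.} The letters $p$, $q$, $n$, $m_0$ and $M$ keep the meaning they have in Theorem \ref{main} throughout sections 1 to 5. Note that $m_0<p$.

\medskip\noindent
\textbf{Frobenius twists.} Let $g$ be a polynomial, a vector or a matrix over a perfect field of characteristic $q$, and let $r\in q^{\ZZ}$. We write $g^{(r)}$ for the result of raising each coefficient of $g$ to the power $r$.

\medskip\noindent
\textbf{Valuations.} Valuations have arbitrary rank, may be trivial, and are written multiplicatively. A valuation $v$ has ring $\cO_v$ and residue field $\kappa_v$, and a bar denotes reduction. For a polynomial or a matrix $g$, we write $|g|_v$, or just $|g|$, for the largest value of a coefficient. An inequality holds \emph{on} a set $Y$ of valuations if it holds at every $v\in Y$. For a nonzero polynomial $g$, the \emph{class} $[g]_v$ is the reduction of any scalar multiple of $g$ of value $1$, taken modulo $\kappa_v^\times$. The class is \emph{trivial} if it equals $[1]_v$.

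\subsection{Some reminders on symbols and cyclic algebras}

A \emph{Steinberg symbol}, or simply a \emph{symbol}, on a field $K$ is a bilinear map $s$ from $K^\times\times K^\times$ to an abelian group such that $s(x,1-x)=0$ for $x\neq0,1$. Suppose that the target has odd exponent. Then $s$ is alternating, and expanding $s(y/x,1-y/x)=0$ gives
\begin{equation}\label{three}
s(x,y)=s(x-y,y)-s(x-y,x)\qquad(x\neq y).
\end{equation}

If $n$ is invertible in $K$, then ${}_n\Br(K)=H^2(K,\mu_n)$. The classes of cyclic algebras of degree dividing $n$ are the cup products $\chi\cup(a)$, where $\chi\in H^1(K,\ZZ/n)$ and $a\in K^\times$. We use the following two results, and only in section 6.

\begin{theorem}\label{known}
Let $K$ be a field.
\begin{itemize}
\item[(i)] \emph{(Merkurjev--Suslin \cite{MS})} If $n$ is invertible in $K$, then $H^2(K,\mu_n^{\otimes2})$ is generated by the values of the symbol $(x,y)\mapsto(x)\cup(y)$.
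\item[(ii)] \emph{(Teichm\"uller, Albert; see section 9.1 of \cite{GS})} If $K$ has characteristic $q>0$, then ${}_q\Br(K)$ is generated by cyclic algebras of degree $q$.
\end{itemize}
\end{theorem}

\section{Some preliminary results}

Let $F$, $E$ and $s$ be as in Theorem \ref{main}. There is nothing to prove if $m=1$, so we assume that $m\geq2$. In particular $p$ is odd. Fix a generator $\theta$ of $k'/k$. For nonzero $g,h\in F[t]$ of degree $<m$, write $s(g,h)$ for $s(g(\theta),h(\theta))$.

Fix also a power $Q$ of $q$ such that $Q\equiv1\pmod n$, and such that $\FF_Q$ contains $k'$ and a copy of each field of characteristic $q$ with at most $m$ elements. We have $g^{(Q)}(\theta)=g(\theta)^Q$ and $g^{(\#k)}(\theta)=\sigma^{-1}(g(\theta))^{\#k}$. Hence
\begin{align}
s(g^{(Q)},h)&=s(g,h),\label{frob}\\
s(g^{(r)},h^{(r)})&=r\,s(g,h)\quad\text{for every power $r$ of $\#k$.}\label{weight}
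\end{align}

The polynomials of degree $\leq m/2$ form a space of dimension $>m/2$, so every element of $E^\times$ is a quotient of the values at $\theta$ of two of them (compare \cite{Bec}). It therefore suffices to show that $s$ vanishes on pairs of polynomials of degree $\leq m/2$. In degree $\leq1$ this follows from \eqref{three}. We argue by induction on $m$ and then on the degree. Until the end of section 5, we may thus assume:

\begin{hypo}\label{H}
Theorem \ref{main} holds for all extensions of degree $<m$. Moreover, $d$ is an integer with $2\leq d\leq m/2$, and $s(g,h)=0$ for all nonzero $g,h$ of degree $<d$.
\end{hypo}

Note that $d$ and $q$ act invertibly on $M$. Let $V$ be the space of polynomials of degree $<d$, with basis $1,t,\dots,t^{d-1}$. For $P$ monic of degree $d$, put
\[
A_P=P-P^{(Q)}\in V,\qquad \phi_P(g)=s(g,P)\quad(g\in V\setminus\{0\}).
\]
By \eqref{three}, two distinct monic polynomials of degree $d$ satisfy
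\begin{equation}\label{difference}
s(P_1,P_2)=\phi_{P_2}(P_1-P_2)-\phi_{P_1}(P_1-P_2).
\end{equation}
Our task is therefore to prove that every $\phi_P$ is zero. This is clear if $P$ is reducible. If $P$ is irreducible, we identify $V$ with the field $L=F[t]/(P)$ and write $N$ for the norm of $L/F$. The first part of the next lemma is the argument of \cite{BT}.

\begin{lemma}\label{BT}
Assume (H \ref{H}), and let $P$ be monic and irreducible of degree $d$.
\begin{itemize}
\item[(i)] The map $\phi_P$ is a homomorphism $L^\times/F^\times\to M$, and $\phi_P(g^{(Q)})=\phi_P(g)$.
\item[(ii)] If $A_P=0$, then $\phi_P=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $g_1,g_2\in V$ be nonzero, and write $g_1g_2=g_3+hP$ with $g_3,h\in V$. We claim that $\phi_P(g_3)=\phi_P(g_1)+\phi_P(g_2)$. This is clear if $h=0$. Otherwise it follows from (H \ref{H}) and \eqref{three}, with $x=g_1(\theta)g_2(\theta)$ and $y=g_3(\theta)$. The last assertion is \eqref{frob}.

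(ii) Here $P\in k[t]$. The extension $L/F$ is cyclic, generated by $\sigma_L:t\mapsto t^{\#k}$, and $g^{(\#k)}=(\sigma_L^{-1}g)^{\#k}$ in $L$. Thus \eqref{weight} says that $\phi_P$ is invariant under $\sigma_L$. Hence $d\,\phi_P=\phi_P\circ N=0$.
\end{proof}

\begin{lemma}\label{small}
Assume (H \ref{H}).
\begin{itemize}
\item[(i)] There is a power $r>1$ of $q$ such that $(r-1)/d\in\ZZ[1/q]$ and $p\nmid r^2-1$.
\item[(ii)] Let $K$ be a perfect field of characteristic $q$, and let $\omega:K^\times\times K^\times\to M$ be bilinear and alternating. If $\omega(x,1-x)=0$ for every $d$-th power $x\neq0,1$, then $\omega$ is a symbol.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $r=q^j$, where $j$ is the order of $q$ modulo the prime-to-$q$ part of $d$. Then $0<2j<2d\leq m_0$.

(ii) Put $\delta(x)=\omega(x,1-x)$. For distinct $x,y\neq0,1$, bilinearity gives the usual five-term relation (see \cite{Sus}):
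\[
\delta(x)-\delta(y)+\delta\Big(\frac yx\Big)-\delta\Big(\frac{1-x^{-1}}{1-y^{-1}}\Big)+\delta\Big(\frac{1-x}{1-y}\Big)=0 .
\]
For $y=x^r$, the last three arguments are $(r-1)$-th powers, hence $d$-th powers. So $\delta(x)=\delta(x^r)$, an equality that is also true when $x^r=x$. As $\delta(x^r)=r^2\delta(x)$, we get $\delta(x)=0$.
\end{proof}

\section{Transvections}

In this section and the next, $P$ is monic and irreducible of degree $d$, and $L=F[t]/(P)$. We introduce two sets of valuations of $F$:
\[
U=\{v:\ |P|_v=1\text{ and }\overline P\text{ is irreducible over }\kappa_v\},\qquad
Z_P=\{v\in U:\ |A_P|_v<1\}.
\]
For $v\in U$, the function $|\cdot|_v$ on $V=L$ is a valuation with residue field $\overline L_v=\kappa_v[t]/(\overline P)$, and $|N(l)|=|l|^d$. The class map is then a homomorphism $L^\times\to\overline L_v^\times/\kappa_v^\times$.

For $l\in L^\times$, let $T_l\in GL_d(F)$ be the matrix of multiplication by $l$. Let $\Gamma$ be the group generated by the $T_l^{(Q^j)}$, for $l\in L^\times$ and $j\in\ZZ$. Let $\cO\subset F$ be the ring generated by all products of an entry of $\gamma$ and an entry of $\gamma^{-1}$, for $\gamma\in\Gamma$. Since $\Gamma^{(Q)}=\Gamma$, the ring $\cO$ is perfect. It is a holomorphy ring of the kind studied by Roquette \cite{Roq}:

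\begin{lemma}
The localizations of $\cO$ at its prime ideals are exactly the rings $\cO_v$ with $v\in U$.
\end{lemma}

\begin{proof}
Let $z\in F$. The first column of $T_{t-z}$ is $(-z,1,0,\dots,0)$. Hence two entries $\alpha,\beta$ of its inverse satisfy $\beta-z\alpha=1$, and $\alpha,z\alpha,\beta,z\beta\in\cO$. In a localization of $\cO$ at a prime, $\beta$ or $z\alpha$ is a unit, so this localization contains $z$ or $1/z$. It is thus a valuation ring of $F$.

It remains to see that $\cO\subset\cO_v$ if and only if $v\in U$. If $v\in U$, then $\Gamma\subset F^\times GL_d(\cO_v)$, so $\cO\subset\cO_v$. Conversely, suppose that $\cO\subset\cO_v$. Then $|T_l||T_l^{-1}|\leq1$, so that $T_l\in F^\times GL_d(\cO_v)$ for all $l$. Since $T_t^{-1}$ has an entry equal to $1$, the matrix $T_t$ is integral, and so is $P$. If a monic $g\in\cO_v[t]$ lifted a proper nonconstant factor of $\overline P$, the reduction of $T_g$ would be nonzero and singular, which is impossible.
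\end{proof}

We identify $\mathrm{Spec}\,\cO$ with $U$. The set $Z_P$ is closed; let $\fa$ be its radical ideal. We write $e_{ij}$, for $0\leq i,j<d$, for the matrix units. The aim of this section is the following result.

\begin{proposition}\textbf{(Elementary matrices in $\Gamma$)}\label{transvections}
Assume (H \ref{H}). Then $1+ce_{ij}\in\Gamma$ for all $c\in\fa$ and $i\neq j$.
\end{proposition}

The proof starts from the fact, familiar from hypergeometric groups \cite{BH}, that two companion matrices differ by a pseudo-reflection. Transvections in overgroups of nonsplit tori were studied by Koibaev \cite{Koi}; we do not need his results.

Let $\lambda:V\to F$ be the coefficient of $t^{d-1}$, and put $V_0=\ker\lambda$. The pairing $(x,y)\mapsto\lambda(xy)$ is perfect on $\cO[t]/(P)$. For $x,y\in L$, let $\nu_{x,y}$ be the endomorphism $l\mapsto\lambda(yl)x$. We define additive groups
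\[
\cA=\{a\in V_0:1+\nu_{a,1}\in\Gamma\},\qquad J(h)=\{c\in F:ch\in\cA\}\quad(h\in V_0\setminus\{0\}),
\]
and we put $J=J(1)$ and $B=\{c\in F:cJ\subset J\}$. The coordinates of elements of $\cA$ lie in $\cO$. Since $\cA^{(Q)}=\cA$, the ring $B$ is perfect. Finally, $T_y\nu_{x,y}T_y^{-1}=\nu_{xy,1}$, so the set of square-zero $\nu$ of rank $\leq1$ with $1+\nu\in\Gamma$ is
\[
\mathcal T=\{\nu_{a/y,\,y}:a\in\cA,\ y\in L^\times\}.
\]

Fix $v\in U\setminus Z_P$. The field $\kappa_v$ does not embed in $\FF_Q$, so it has more than $d$ elements. Call an element of $F$ or $L$ \emph{normalized} if its value at $v$ is $1$. Call a set $X\subset F$ \emph{controlled} if $fX\subset B$ for some normalized $f\in B$. A set of vectors, matrices or tensors is controlled if the set of their coordinates is.

Finite unions, sums and products of controlled sets are controlled, and so is the set of $q$-th roots of a controlled set. Moreover:
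\begin{equation}\label{ring}
\text{if $X$ is controlled and $X^{(Q)}=X$, the ring generated by $X$ is controlled.}
\end{equation}
Indeed, if $fX\subset B$, then $f^{1/Q^j}X\subset B$ for all $j$. Taking $Q^j\geq e$, we get $fx_1\cdots x_e\in B$ for all $x_1,\dots,x_e\in X$.

\begin{lemma}\label{first}
The group $\cA$ contains a normalized element. Moreover, some $\gamma\in\Gamma$ is the identity on $V_0$ and is such that $\det\gamma$ and $\det\gamma-1$ are normalized.
\end{lemma}

\begin{proof}
As polynomials, $T_tg=tg-\lambda(g)P$, so $T_t^{(Q)}=T_t+\nu_{A_P,1}$. For $z\in\cO_v$, the group $\Gamma$ therefore contains
\[
\gamma_z=(T_t-z)^{-1}(T_t^{(Q)}-z)=1+\nu_{w_z,1},\qquad w_z=A_P/(t-z)\in L .
\]
We have $\lambda(w_z)=-A_P(z)/P(z)$, and $\det\gamma_z=1+\lambda(w_z)=P^{(Q)}(z)/P(z)$ is normalized. Using $\lambda\circ\gamma_z=(\det\gamma_z)\lambda$, one finds
\[
\gamma_z\gamma_{z'}\gamma_z^{-1}\gamma_{z'}^{-1}=1+\nu_{a,1},\qquad
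a=\frac{\lambda(w_{z'})w_z-\lambda(w_z)w_{z'}}{\det(\gamma_z\gamma_{z'})}.
\]
Since $\overline{A_P}\neq0$ and $\#\kappa_v>d$, we can choose $z$ with $A_P(z)$ normalized, and $z'$ with $\bar z'\neq\bar z$. The reductions of $w_z$ and $w_{z'}$ are linearly independent, so $a$ is normalized. Take $\gamma=\gamma_z$.
\end{proof}

\begin{lemma}\label{control}\leavevmode
\begin{itemize}
\item[(i)] The group $J$ contains a normalized element. For each normalized $h\in V_0$, there is a normalized $u\in F$ with $uJ\subset J(h)$.
\item[(ii)] Finite subsets of $\cO_v$ are controlled.
\item[(iii)] The sets $\cA$ and $\{l\otimes l^{-1}:l\in L^\times\}\subset L\otimes_FL$ are controlled.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $d\geq3$.
\begin{itemize}
\item Let $a,b\in\cA$ and $h\in V_0\setminus\{0\}$. The endomorphisms $\nu=\nu_{h,b/h}$ and $\nu'=\nu_{a,1}$ lie in $\mathcal T$, and $\nu'\nu=0$. The commutator of $1+\nu$ and $1+\nu'$ is thus $1+\nu\nu'$, which shows that
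\begin{equation}\label{closure}
\lambda(ab/h)\in J(h).
\end{equation}

\item We show that the reductions of elements of $\cA$ span $\overline V_0$. Take $a\in\cA$ normalized, and consider the form $h\mapsto N(h)\lambda(\bar a^2/h)$ of degree $d-1$ on $\overline V_0$. Split the \'etale algebra $\overline L_v$ over an algebraic closure. Then $\lambda=\sum\lambda_ih_i$ with all $\lambda_i\neq0$, and the form is $\sum\lambda_i\bar a_i^2\prod_{j\neq i}h_j$. It is nonzero at a point of $\ker\lambda$ with exactly one zero coordinate, and such points exist as $d\geq3$. Since $\#\kappa_v>d$, the product of this form with a nonzero linear form cannot vanish at all $\kappa_v$-points of $\overline V_0$. So the $\kappa_v$-points where the form is nonzero span $\overline V_0$, and we conclude by \eqref{closure}.

As $2d-4\geq d-1$, the products $\bar a\bar b$ with $a,b\in\cA$ then span $\overline L_v$. By \eqref{closure}, $J(h)$ contains a normalized element for each normalized $h\in V_0$.

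\item Let $h,h'\in V_0$ be normalized, with independent reductions. The form $x\mapsto\lambda(x\bar h/\bar h')$ is nonzero on $\overline V_0$, so $u=\lambda(bh/h')$ is normalized for some $b\in\cA$. By \eqref{closure}, $uJ(h)\subset J(h')$. Passing through a third vector, we get such an inclusion for any normalized $h,h'$. This proves (i).

By \eqref{closure} again, $\lambda(1/t)JJ\subset J(t)$, and $\lambda(1/t)=-1/P(0)$ is normalized. So $uJ\subset B$ for some normalized $u$. Hence, for each normalized $h\in V_0$, there is a normalized $u_h\in F$ with $u_hJ(h)\subset B$.

\item Consider the linear forms $a\mapsto u_h\lambda(ab/h)$ on $V_0$, for $b\in\cA$ and $h$ normalized. They are integral at $v$ and send $\cA$ into $B$. By the previous point, their reductions have no common zero other than $0$. So we can choose among them a basis $\ell_1,\dots,\ell_{d-1}$ of the dual of $V_0\cap\cO_v[t]$. Given $z\in\cO_v$, choose a normalized $h$ with $\ell_1(h)=1$ and $\ell_2(h)=z$, and a normalized $c\in J(h)$. Then $c$ and $cz$ lie in $B$, which proves (ii). The coordinates on $V_0$ are $\cO_v$-linear combinations of the $\ell_i$, so $\cA$ is controlled.

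\item Choose $a_i,b_i\in\cA$ such that the $a_ib_i$ form a basis of $\cO_v[t]/(P)$. By \eqref{closure}, $\lambda(a_ib_i/h)h\in\cA$ for all $h\in V_0\setminus\{0\}$. So the tensors $h\otimes h^{-1}$ form a controlled set. As $2(d-1)>d$, every $l\in L^\times$ is a quotient of two elements of $V_0$. This gives (iii).
\end{itemize}

Suppose now that $d=2$. Then $V_0=F$ and $\cA=J$, and (i) follows from Lemma \ref{first}. If $\gamma\in\Gamma$ fixes $1$, it conjugates $\nu_{a,1}$ to $\nu_{a/\det\gamma,1}$, so $(\det\gamma)^{\pm1}\in B$. By Lemma \ref{first}, $B$ contains an element $c$ with $c$ and $c-1$ normalized. Applying the same remark to $T_{\gamma l}^{-1}\gamma T_l$ with $\gamma=1+\nu_{a,1}$, we find that $B$ contains
\[
b_l(a)=\frac{N(l+a\lambda(l))}{N(l)}-1\qquad(a\in J,\ l\in L^\times).
\]
It therefore contains
\[
b_l(ca)-c\,b_l(a)=c(c-1)\,a^2\lambda(l)^2/N(l).
\]
Given $z\in\cO_v$, choose $l$ with $\lambda(l)=1$ and $\lambda(tl)=z$, and take $a$ normalized. Using $l$ and $tl$ in this formula, we get a normalized $f\in B$ with $fz^2/N(t)\in B$. The case $z=1$ shows that $\{N(t)\}$ is controlled, and so $\{z^2\}$ is controlled for every $z\in\cO_v$. We deduce (ii) by polarization if $q$ is odd, and by taking square roots if $q=2$.

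Write $l=x+yt$. Each of the forms $x$, $y$, $x+y$ is of the shape $\lambda(l_0l)$ with $l_0$ normalized. So the elements $a^2$, $x^2/N(l)$, $y^2/N(l)$ and $(x+y)^2/N(l)$ form a controlled set as $a$ and $l$ vary. Polarizing or taking square roots again, we see that the elements $a$ and $xy/N(l)$ do too. This gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{transvections}]
Let $v\in U\setminus Z_P$. By Lemma \ref{control}, the set $\mathcal T$ is controlled. For $i\neq j$, we have $e_{ij}=\nu_{x,y}$ with $xy$ a normalized element of $V_0$. So $\mathcal T$ contains $uJe_{ij}$ for some normalized $u$, and in particular a normalized multiple of $e_{ij}$. Since $\Gamma$ normalizes $\mathcal T$, the set $\{\gamma e_{ij}\gamma^{-1}:\gamma\in\Gamma\}$ is controlled. The same holds for $e_{ii}=e_{ij}e_{ji}$. The entries of these matrices are the generators of $\cO$, so $\cO$ is controlled by \eqref{ring}.

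It follows that, for $i\neq j$, the ideal $\{c\in\cO:1+c\,\cO e_{ij}\subset\Gamma\}$ contains an element normalized at $v$. Its zero set is thus contained in $Z_P$. This ideal is stable under $Q$-th roots, hence radical, so it contains $\fa$.
\end{proof}

\section{The support of $\phi_P$}

We keep the notation of section 2. The units of $R=\cO[t]/(P)$ are the elements $g=\sum g_it^i$ whose coordinates generate the unit ideal of $\cO$. We operate on these unimodular rows much as one does with Mennicke symbols \cite{BMS}, using the fact that their norms are units.

\begin{proposition}\textbf{(Support)}\label{support}
Assume (H \ref{H}). If $l\in L^\times$ has trivial class at every $v\in Z_P$, then $\phi_P(l)=0$.
\end{proposition}

\begin{proof}
Write $\phi=\phi_P$. By Lemma \ref{BT}(i), the function $\phi\circ\gamma-\phi$ is constant for each generator $\gamma$ of $\Gamma$, hence for each $\gamma\in\Gamma$. The constant is zero if $\gamma$ fixes a nonzero vector. By Proposition \ref{transvections}, we may therefore add $cg_j$ to $g_i$, for $c\in\fa$ and $i\neq j$, without changing $\phi(g)$.

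\medskip\noindent
\emph{Step 1. Let $g\in R^\times$ satisfy $g_1,\dots,g_{d-1}\in\fa$. Let $x$ be one of its coordinates, and let $I$ be the ideal generated by the others, $h_1,\dots,h_{d-1}$. If $c\in\cO$ is invertible modulo $I$, then replacing $x$ by $c^dx$ does not change $\phi(g)$.}

We have $x\cO+I=\cO$ and $xI\subset\fa$. Choose $c'\in\cO$ congruent to $c$ modulo $I^2$ and to $1$ modulo $x^2$. The element $c'+\sum_jx^2h_j^2t^j$ is unimodular, because a maximal ideal containing all the $xh_j$ contains $x$ or $I$. Its norm $u$ is a unit, congruent to $c^d$ modulo $I^2$ and to $1$ modulo $x^2$. Thus $(c^d-u)x\in\fa I$ and $u^{-1}h_j-h_j\in\fa x$. With obvious notation,
\[
\phi(c^dx,h)=\phi(ux,h)=\phi(x,u^{-1}h)=\phi(x,h).
\]

\noindent
\emph{Step 2. For each $v\in U$, there is $f_v\in\cO$ with $|f_v|_v=1$ such that $\phi(g)=0$ for all $g\in R^\times$ with $g\equiv1\pmod{f_v\fa R}$.}

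Take $r$ as in Lemma \ref{small}, and put $r'=r^2$, so that $(r'-1)/(2d)\in\ZZ[1/q]$. Since $\cO$ is perfect, Step 1 allows us to replace each $g_i$ by $g_i^{r'}$ in turn. So $\phi(g^{(r')})=\phi(g)$ whenever $g\in R^\times$ is congruent to $1$ modulo $\fa R$.

Let $\beta$ be the $\cO$-linear endomorphism of $R$ that sends $t^i$ to $t^{ir'}$ for $i<d$. Then $g^{r'}=\beta(g^{(r')})$. By the Vandermonde formula, $\det\beta=\mathrm{disc}(P)^{(r'-1)/2}$, which is the $d$-th power of a unit. Since $\beta$ fixes $1$, we can write over $\cO_v$
\[
\beta=\mathrm{diag}(1,\det\beta,1,\dots,1)\,\varepsilon_1\cdots\varepsilon_e,
\]
where each factor $\varepsilon$ has the form $1+ce_{ij}$ with $j\geq1$, $i\neq j$ and $c\in\cO_v$. Let $f\in\cO$, with $|f|_v=1$, be a common denominator of these $c$.

Suppose that $g\in R^\times$ is congruent to $1$ modulo $f^b\fa R$ with $b\geq2$. Then $\varepsilon g\equiv1\pmod{f^{b-1}\fa R}$. It is unimodular, as one checks separately at the primes that contain $f$ and at the others. We claim that $\phi(\varepsilon g)=\phi(g)$.
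\begin{itemize}
\item If $i\geq1$, write $cg_j=(cg_j)g_0+c(1-g_0)g_j$. Both $cg_j$ and $c(1-g_0)$ lie in $\fa$.
\item If $i=0$, put $I=(g_1,\dots,g_{d-1})$. Then $(cg_j)^2=(c^2g_j)g_j\in I$, so $1+cg_j/g_0$ is unipotent in $\cO/I^2$. It is a $d$-th power there, by Hensel's lemma and the surjectivity of Frobenius. We conclude by Step 1, since $I^2\subset\fa I$.
\end{itemize}
Step 1 also applies to the diagonal factor. So, for $f_v=f^{e+1}$ and $g$ as in the statement of Step 2, we have $r'\phi(g)=\phi(\beta g^{(r')})=\phi(g^{(r')})=\phi(g)$. As $p\nmid r'-1$, this gives $\phi(g)=0$.

\medskip\noindent
\emph{Step 3. Conclusion.} Call an ideal $\fc$ of $\cO$ \emph{good} if $\phi(l)=0$ whenever $l$ has trivial class on the zero set of $\fc$. For such an $l$, the element $l^d/N(l)$ lies in $R^\times$ and is congruent to $1$ modulo $\sqrt\fc\,R$. For large $j$, its $q^j$-th power is congruent to $1$ modulo $\fc R$. It is therefore enough to test goodness on units $g\equiv1\pmod{\fc R}$, and the ideals $f_v\fa$ are good.

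Let $\fc_1$ and $\fc_2$ be good proper ideals, and let $g=1+x_1+x_2$ be a unit, with $x_i\in\fc_iR$. Then $1+x_1$ is nonzero and has trivial class on the zero set of $\fc_1$, while $g/(1+x_1)$ has trivial class on that of $\fc_2$. So $\fc_1+\fc_2$ is good. Finitely many $f_v$ generate the unit ideal, hence $\fa$ is good.
\end{proof}

\section{Variation of the polynomial}

In this section, $P$, $P'$ and the $P_i$ are monic of degree $d$. We abbreviate $A_{P_i}$, $Z_{P_i}$, $\phi_{P_i}$ to $A_i$, $Z_i$, $\phi_i$.

\subsection{Isolated sets of valuations}

Let $\mathcal V$ be the set of valuations of $F$ whose residue field does not contain $\FF_{Q^{d!}}$. It contains every $Z_P$: for $v\in Z_P$, the irreducible polynomial $\overline P$ has its coefficients in $\FF_Q$, and hence its roots in $\FF_{Q^{d!}}$. A \emph{gauge} is a function on $\mathcal V$ of the form $v\mapsto|\pi|_v^{1/e}$, with $\pi\in F^\times$ and $e\geq1$. Its values lie in the divisible hulls of the value groups.

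\begin{lemma}\label{gauge}
Gauges are stable under products, inverses and maxima. In particular, $|g|$ is a gauge for each nonzero polynomial $g$. For every gauge $\rho$ there is $\eta\in F^\times$, called a \emph{cutoff} for $\rho$, such that $|\eta-1|\leq\rho$ where $\rho<1$, and $|\eta|\leq\rho^{-1}$ where $\rho>1$.
\end{lemma}

\begin{proof}
Let $\Phi(x,y)$ be the homogenized minimal polynomial of a generator of $\FF_{Q^{d!}}/\FF_q$, with $\Phi(1,0)=1$. On $\mathcal V$ we have $|\Phi(x,y)|=\max(|x|,|y|)^{\deg\Phi}$, which gives stability under maxima. If $\rho=|\pi|^{1/e}$, take $\eta=1/\Phi(1,\pi)$.
\end{proof}

\begin{definition}
Let $P$ be irreducible, with $A_P\neq0$. A set $Y\subset Z_P$ is \emph{isolated} if there is a gauge $\rho$ with $\rho\leq|A_P|$ on $Y$ and $\rho\geq1$ on $Y'=Z_P\setminus Y$.
\end{definition}

Replacing $\rho$ by $\rho^2/|A_P|$, we may assume that $\rho\geq|A_P|^{-1}$ on $Y'$. We then say that $\rho$ \emph{isolates} $Y$ in $Z_P$. In that case $\rho^{-1}$ isolates $Y'$.

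Let $G_Y$ be the image of $L^\times$ in $\prod_{v\in Y}\overline L_v^\times/\kappa_v^\times$, divided by its subgroup of $n$-th powers. Since $d$ is prime to $n$, each element of $G_Y$ is represented by some $u=l^d/N(l)$, and $|u|=1$ on $Z_P$. Let $Y$ be nonempty and isolated by $\rho$, and let $\eta$ be a cutoff for $\rho$. Then $1+\eta(u-1)$ has the class of $u$ on $Y$ and trivial class on $Y'$. It follows that $G_{Z_P}=G_Y\times G_{Y'}$. By Proposition \ref{support}, we obtain a decomposition
\[
\phi_P=\phi_P^Y+\phi_P^{Y'},\qquad \phi_P^Y:G_Y\to M,\quad \phi_P^{Y'}:G_{Y'}\to M .
\]
The twist $g\mapsto g^{(Q)}$ acts on both factors and preserves $\phi_P$, so it preserves both summands.

For two functions on $Y$, write $\alpha\asymp\beta$ if $\alpha^j\leq\beta$ and $\beta^j\leq\alpha$ on $Y$ for some $j\geq1$.

\begin{definition}
Let $Y\subset Z_P$ be nonempty and isolated. A \emph{neighbour of $P$ along $Y$} is a polynomial $P'$ such that $|P'-P|<1$ and $|A_{P'}|\asymp|A_P|$ on $Y$.
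\end{definition}

We shall often use the fact that, where $0<|g|<1$, the polynomials $g$ and $g-g^{(Q)}$ have the same value and the same class. For a neighbour $P'$ this gives $|P'-P|=|A_{P'}-A_P|$ on $Y$. The polynomial $P'$ is irreducible, and $Y\subset Z_{P'}$. A valuation in $Z_{P'}$ with $|P'-P|<1$ lies in $Z_P$, so a large power of $\max(\rho,|P'-P|)$ shows that $Y$ is isolated in $Z_{P'}$. The group $G_Y$ is the same for $P$ and $P'$. Thus $\phi_{P'}^Y:G_Y\to M$ is defined.

\subsection{The bilinear form attached to an isolated set}

Let $Y\subset Z_P$ be nonempty and isolated. Neighbours are taken along $Y$.

\begin{lemma}\label{key}
Assume (H \ref{H}). Let $P_1\neq P_2$ be neighbours of $P$, and put $D=P_1-P_2$. Suppose that $|D|\geq1$ on $Z_1\setminus Y$. Then $\phi_2^Y-\phi_1^Y$ takes the same value at $A_1$, $A_2$ and $D$.
\end{lemma}

\begin{proof}
We also have $|D|\geq1$ on $Z_2\setminus Y$, so the hypothesis is symmetric. Put $D_j=P_1^{(Q^j)}-P_2$, with $j$ so large that $|A_1|^{Q^j}<|A_2|$ on $Y$.
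\begin{itemize}
\item On $Y$ we have $|D_j|<1$ and $D_j-D_j^{(Q)}=A_1^{(Q^j)}-A_2$. So $D_j\neq0$ and $[D_j]=[A_2]$.
\item On $Z_1\setminus Y$ we have $|D_j-D|<1$, so $[D_j]=[D]$.
\item On $Z_2\setminus Y$ we have $|D_j-D^{(Q^j)}|<1$, so $[D_j]=[D^{(Q^j)}]$.
\end{itemize}
By \eqref{frob}, replacing $P_1$ by $P_1^{(Q^j)}$ changes neither $\phi_1$ nor $s(P_1,P_2)$. So \eqref{difference} gives
\[
\phi_2(D_j)-\phi_1(D_j)=\phi_2(D)-\phi_1(D).
\]
The contributions of $Z_1\setminus Y$ and $Z_2\setminus Y$ cancel. What remains is the equality of the values at $A_2$ and $D$. The case of $A_1$ follows by symmetry.
\end{proof}

\begin{lemma}\label{position}
Let $P_1,\dots,P_e$ be neighbours of $P$, with $e\geq1$, and let $y\in G_Y$. There is a neighbour $P'$, distinct from the $P_i$, such that $A_{P'}$ represents $y$ and $|P'-P_i|\geq1$ on $Z_i\setminus Y$ for every $i$.
\end{lemma}

\begin{proof}
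Represent $y$ by an element of value $1$ on $Y$, and multiply it by a scalar whose value is a large power of $|A_P|$. We obtain a representative $a\in V$ with $|a|\asymp|A_P|$ and $|a|<|A_i|$ on $Y$ for all $i$. Let $\rho_i$ isolate $Y$ in $Z_i$, and put $\rho=\max_i\rho_i$. Choose $j$ with $|A_P|^{Q^j}<|a|$ and $\rho^j<|a|$ on $Y$. Write $P^{(Q^j)}+a=t^d+g$, let $\eta$ be a cutoff for $\rho^j\max(1,|g|)$, and put $P'=t^d+\eta g$.

On $Y$, we have $|P'-P^{(Q^j)}-a|<|a|$, hence $|A_{P'}-a|<|a|$. On $Z_i\setminus Y$, we have $|\eta g|<1$, so $P'$ reduces to $t^d\neq\overline{P_i}$.
\end{proof}

\begin{proposition}\label{form}
Assume (H \ref{H}). There are a homomorphism $\chi:G_Y\to M$ and an alternating bilinear map $\omega:G_Y\times G_Y\to M$ such that, for every neighbour $P'$ of $P$,
\[
\phi_{P'}^Y(y)=\omega(A_{P'},y)+\chi(y)\qquad(y\in G_Y).
\]
\end{proposition}

\begin{proof}
For $P_i$, $y$ and $P'$ as in Lemma \ref{position}, Lemma \ref{key} gives
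\begin{equation}\label{sym}
\phi_i^Y(y)+\phi_{P'}^Y(A_i)=\phi_i^Y(A_i)+\phi_{P'}^Y(y).
\end{equation}
Suppose that $A_1$ and $A_2$ have the same image $x\in G_Y$. Subtracting the cases $i=1$ and $i=2$ shows that the homomorphism $\phi_1^Y-\phi_2^Y$ is constant, hence zero. So $\phi_1^Y$ depends only on $x$; call it $\psi_x$. Every $x$ occurs, by Lemma \ref{position}, and \eqref{sym} becomes
\[
\psi_x(y)+\psi_y(x)=\psi_x(x)+\psi_y(y).
\]
Put $\chi=\psi_1$. The case $x=1$ gives $\psi_y(y)=\chi(y)$. Hence $\omega(x,y)=\psi_x(y)-\chi(y)$ is antisymmetric. It is linear in $y$, so it is bilinear, and it is alternating since $n$ is odd.
\end{proof}

We say that a polynomial $x$ is \emph{moderate} if $|A_P|^j\leq|x|\leq|A_P|^{-j}$ on $Y$ for some $j$.

\begin{proposition}\label{moderate}
Assume (H \ref{H}). If $x\in V\setminus\{1\}$ is moderate, then $\omega(x,1-x)=0$.
\end{proposition}

\begin{proof}
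Choose $b\in F^\times$ whose value is a large power of $|A_P|$, and put $a=bx$. Then $|a|\asymp|A_P|$ and $|b|\asymp|A_P|$ on $Y$. Put $P_1=P^{(Q^j)}+a$, with $|A_P|^{Q^j}<\min(|a|,|b|)$ on $Y$. This is a neighbour of $P$, and $[A_1]=[a]$ on $Y$.

Let $\rho_1$ isolate $Y$ in $Z_1$, and put $Y'=Z_1\setminus Y$. Choose $e\geq2$ with $\rho_1^e<|b|$ on $Y$. Let $\eta$ be a cutoff for $\rho_1^e\max(1,|a-b|)$, and put $P_2=P_1-\eta(a-b)$. Then $|A_2-b|<|b|$ on $Y$, and $|A_2-A_1|<|A_1|$ on $Y'$. So $P_2$ is a neighbour of $P_1$ along the whole of $Z_1$. Lemma \ref{key}, applied with $Z_1$ in place of $Y$, shows that $\phi_2^{Z_1}-\phi_1$ takes the same value at $A_2$ and at $a-b$. By Proposition \ref{form}, the part of this difference along $Y'$ is zero, and its part along $Y$ is $\omega(b/a,\cdot)$. Hence $\omega(b/a,(a-b)/b)=0$, as required.
\end{proof}

\section{Vanishing of symbols}

Let $P$ be monic and irreducible of degree $d$, with $A_P\neq0$. For a monic $P_0\in\FF_Q[t]$ of degree $d$, let $k_1$ be the field generated over $k$ by its coefficients. Let $Y$ be the set of $v\in Z_P$ such that some $k$-embedding $k_1\to\kappa_v$ sends $P_0$ to $\overline P$. As $P_0$ runs through representatives of the conjugacy classes over $k$, the nonempty sets $Y$ form a finite partition of $Z_P$.

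Each $Y$ is isolated. To see this, choose $f\in k[X_0,\dots,X_{d-1}]$ whose zeros in $\FF_Q^d$ are exactly the coefficient vectors of the conjugates of $P_0$, and let $c\in F$ be its value at the coefficients of $P$. Then $|c|=1$ on $Z_P\setminus Y$, and $|c|=|c-c^Q|\leq|A_P|$ on $Y$. So the gauge $\max(|c|,|A_P|)$ is suitable.

Fix such a nonempty $Y$, and let $\chi$ and $\omega$ be given by Proposition \ref{form}. Put
\[
F_1=F\otimes_kk_1,\qquad E_1=F_1[t]/(P_0).
\]
The field $F_1$ is perfect, and the algebraic closure of $\FF_q$ in it is $k_1$. The polynomial $P_0$ is irreducible over $k_1$. So $E_1/F_1$ is an extension of the type considered in Theorem \ref{main}, of degree $d<m$. Let $\sigma_1:t\mapsto t^{\#k_1}$ be the generator of its Galois group, and let $N_1$ be its norm.

Each $v\in Y$ splits completely in $F_1$. Exactly one of its extensions satisfies $|P-P_0|<1$; we still call it $v$. There $|P-P_0|=|A_P|$, whereas $|P-P_0|=1$ at the other extensions. We identify $E_1$ with the space of polynomials of degree $<d$ over $F_1$, so that $V\subset E_1$. Then $|\cdot|_v$ is a valuation on $E_1$ with residue field $\overline L_v$. In particular, classes and moderate elements make sense in $E_1$.

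\begin{lemma}\label{approx}
If $x\in E_1$ is moderate, there is $\tilde x\in V$ with $|\tilde x-x|<|x|$ on $Y$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{gauge} over $F_1$, and let $\eta\in F_1$ be a cutoff for
\[
\big(|P-P_0|^2/|A_P|\big)^j\max(1,|x|),
\]
with $j$ large. At $v\in Y$ we have $|\eta-1|<1$. At the other extensions of the same valuation of $F$, we have $|\eta x|\leq|A_P|^j<|x|_v$. Take $\tilde x=\mathrm{Tr}_{F_1/F}(\eta x)$, the trace being applied to each coefficient.
\end{proof}

Apply this lemma to $x^d/N_1(x)$, for $x\in E_1^\times$. It shows that the image of $E_1^\times$ in $\prod_{v\in Y}\overline L_v^\times/\kappa_v^\times$, which contains that of $L^\times$, is killed by $d$ modulo the latter. We obtain a surjective homomorphism $E_1^\times/F_1^\times\to G_Y$, through which we view $\chi$ and $\omega$ as defined on $E_1^\times$.

\begin{lemma}\label{local}
Assume (H \ref{H}). Let $y_1,y_2\in E_1^\times$. If at each $v\in Y$ one of $[y_1]_v$ and $[y_2]_v$ is trivial, then $\omega(y_1,y_2)=0$.
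\end{lemma}

\begin{proof}
Let $u_i\in V=L$ approximate $y_i^d/N_1(y_i)$ as in Lemma \ref{approx}. It suffices to show that $\omega(u_1,u_2)=0$, and we may assume that $u_1\neq1$. We compute in $L$. On $Y$ we have $|u_i|=1$ and $|(u_1-1)(u_2-1)|<1$, so $u=1+(u_1-1)u_2$ has the same reduction as $u_1$. By Proposition \ref{moderate},
\[
0=\omega(u,1-u)=\omega(u_1,1-u_1)+\omega(u_1,u_2)=\omega(u_1,u_2).\qedhere
\]
\end{proof}

\begin{proposition}\label{steinberg}
Assume (H \ref{H}). Then $\omega$ is a symbol on $E_1$.
\end{proposition}

\begin{proof}
Let $x\in E_1\setminus\{0,1\}$.
\begin{itemize}
\item Suppose that $x$ is moderate, and take $\tilde x$ as in Lemma \ref{approx}. It has the same classes as $x$, so we may assume that $\tilde x\neq1$. The classes of $1-x$ and $1-\tilde x$ can differ only where $|1-x|<|x|$, and there $[x]$ is trivial. By Lemma \ref{local} and Proposition \ref{moderate}, $\omega(x,1-x)=\omega(\tilde x,1-\tilde x)=0$.

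\item Suppose that $x=y^d$ is a $d$-th power. Then $x=cu$, where $c=N_1(y)\in F_1^\times$ and $|u|=1$ on $Y$. Choose $\pi\in F^\times$ whose value is a positive power of $|A_P|$, and put
\[
z_0=1+\pi t/c,\qquad z_1=1+\pi ct,\qquad z_2=1+\pi t\,\frac{c-u}{1-x}.
\]
Replacing $\pi$ by $\pi^2$ if necessary, we may assume that $z_2\neq0$. The element $x'=xz_0/z_1$ satisfies $1-x'=(1-x)z_2/z_1$. It is moderate, since $|x'|=\max(|c|,|\pi|)/\max(1,|\pi c|)$. Expanding $\omega(x',1-x')=0$ gives
\begin{multline*}
0=\omega(x,1-x)+\omega(z_0,1-x)+\omega\Big(z_1,\frac x{1-x}\Big)+\omega(x,z_2)\\
+\omega(z_0,z_2/z_1)-\omega(z_1,z_2).
\end{multline*}
The classes of $z_0$, $z_1$ and $z_2$ can be nontrivial only where $|c|<1$, $|c|>1$ and $|1-x|<1$ respectively. These three sets are disjoint, and the classes of $1-x$, $x/(1-x)$ and $x$ are respectively trivial on them. By Lemma \ref{local}, all terms but the first vanish. So $\omega(x,1-x)=0$.
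\end{itemize}
Lemma \ref{small}(ii) now gives the general case.
\end{proof}

\begin{proposition}\label{weights}
Assume (H \ref{H}). For $x,y\in E_1^\times$, we have
\[
\chi(\sigma_1y)=\chi(y),\qquad\omega(\sigma_1x,\sigma_1y)=\#k_1\cdot\omega(x,y).
\]
\end{proposition}

\begin{proof}
Put $r=\#k_1$, a power of $\#k$. Since $\overline P^{(r)}=\overline P$ on $Y$, the twist $g\mapsto g^{(r)}$ induces an automorphism $\tau$ of $G_Y$. Let $P'$ be a neighbour of $P$. Then $P''=P'^{(r)}$ is also one, with $Z_{P''}=Z_{P'}$ and $A_{P''}=A_{P'}^{(r)}$. By \eqref{weight}, $\phi_{P''}(g^{(r)})=r\,\phi_{P'}(g)$. Taking $g$ with trivial class on $Z_{P'}\setminus Y$ and letting $P'$ vary, we get
\[
\omega(\tau x,\tau y)+\chi(\tau y)=r\,\big(\omega(x,y)+\chi(y)\big)\qquad(x,y\in G_Y).
\]
The case $x=1$ gives $\chi(\tau y)=r\chi(y)$, and then $\omega(\tau x,\tau y)=r\,\omega(x,y)$. In $E_1$ we have $(\sigma_1x)^{(r)}=x^r$. Therefore $r\chi(\sigma_1y)=r\chi(y)$ and $r\,\omega(\sigma_1x,\sigma_1y)=r^2\omega(x,y)$.
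\end{proof}

\begin{theorem}\textbf{(Vanishing of symbols)}\label{vanishing}
Under the hypotheses of Theorem \ref{main}, the symbol $s$ is zero.
\end{theorem}

\begin{proof}
By section 1, we may assume (H \ref{H}), and it is enough to prove that $\phi_P=0$ for $P$ irreducible of degree $d$ with $A_P\neq0$. By Proposition \ref{support}, $\phi_P$ is the sum of the $\phi_P^Y$, where $Y$ runs through the above partition of $Z_P$. Fix one such $Y$. By Proposition \ref{weights}, $d\chi=\chi\circ N_1=0$, so $\chi=0$. By Propositions \ref{steinberg} and \ref{weights}, $\omega$ satisfies the hypotheses of Theorem \ref{main} for $E_1/F_1$. This extension has degree $d<m$, so $\omega=0$. Hence $\phi_P^Y=\omega(A_P,\cdot)+\chi=0$.
\end{proof}

\section{Applications to the Brauer group}

\begin{theorem}\textbf{(Generation by cyclic algebras)}\label{brauer}
Let $F$ be a field of characteristic $q>0$ and $p$ a prime number.
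\begin{itemize}
\item[(i)] The group ${}_p\Br(F)$ is generated by cyclic algebras of degree $p$.
\item[(ii)] Suppose that $p\neq q$, and let $n$ be a power of $p$ such that $[F(\mu_n):F]$ is prime to $p$. Then the cup product
\[
H^1(F,\ZZ/n)\otimes H^1(F,\mu_n)\longrightarrow H^2(F,\mu_n)={}_n\Br(F)
\]
is surjective.
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) is Theorem \ref{known}(ii) if $p=q$. Otherwise it is the case $n=p$ of (ii), since $[F(\mu_p):F]$ divides $p-1$.

Let us prove (ii). A given class in $H^2(F,\mu_n)$ comes from a finitely generated subfield $F_0$, which we can choose with $[F_0(\mu_n):F_0]=[F(\mu_n):F]$. Purely inseparable extensions do not change Galois cohomology with these coefficients. We may thus assume that $F$ is the perfect closure of a finitely generated field. The algebraic closure $k$ of $\FF_q$ in $F$ is then finite. Put $k'=k(\mu_n)$ and $E=F(\mu_n)=F\otimes_kk'$. The degree $m=[E:F]$ is the order of $\#k$ modulo $n$. Being prime to $p$, it is also the order of $\#k$ modulo $p$, so it divides $m_0$.

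Let $M$ be the cokernel of the cup product. Choose an isomorphism $\xi:\mu_n\to\ZZ/n$, viewed as an element of $H^0(E,\mathrm{Hom}(\mu_n,\ZZ/n))$. Define a symbol on $E$ by
\[
s(x,y)=\text{the class of }\ \mathrm{cor}_{E/F}\big((x)\cup(y)\cup\xi\big)\ \text{ in }M .
\]
The corestriction is surjective because $m$ is prime to $n$. By Theorem \ref{known}(i), the values of $s$ therefore generate $M$. The projection formula gives $s(F^\times,E^\times)=0$. Finally, $\sigma\xi=(\#k)^{-1}\xi$ and $\mathrm{cor}_{E/F}\circ\sigma=\mathrm{cor}_{E/F}$, so that $s(\sigma x,\sigma y)=\#k\cdot s(x,y)$. Theorem \ref{vanishing} gives $s=0$, hence $M=0$.
\end{proof}

\begin{corollary}\label{applications}
The three assertions of Theorem \ref{intro-app} hold.
\end{corollary}

\begin{proof}
(i) By primary decomposition and Theorem \ref{brauer}, the class of the algebra is a sum of classes of cyclic algebras whose degrees are primes dividing $e$. The compositum of the corresponding cyclic extensions splits it.

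(ii) Some cyclic algebra $(K/F,a)$ of degree $p$ is not split. Then $K/F$ is a cyclic field extension of degree $p$, and $a$ is not a $p$-th power.

(iii) In positive characteristic this follows from (ii). In characteristic $0$ it is already known: such a field contains all roots of unity (see section 3 of \cite{ABGV}), and Theorem \ref{known}(i) applies.
\end{proof}

\begin{remark}
The bound $m\leq m_0$ was used to make $d$ invertible in $M$ and to obtain Lemma \ref{small}(i). This is why the proof does not cover the prime powers $n$ for which $p$ divides $[F(\mu_n):F]$.
\end{remark}

\begin{thebibliography}{ABGV}

\bibitem[Alb]{Alb} A. A. Albert, \emph{Simple algebras of degree $p^e$ over a centrum of characteristic $p$}, Trans. Amer. Math. Soc. 40 (1936), 112--126.

\bibitem[Ami]{Ami} S. A. Amitsur, \emph{Division algebras. A survey}, in Algebraists' homage, Contemp. Math. 13 (1982), 3--26.

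\bibitem[ABGV]{ABGV} A. Auel, E. Brussel, S. Garibaldi and U. Vishne, \emph{Open problems on central simple algebras}, Transform. Groups 16 (2011), 219--264.

\bibitem[BMS]{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem[BT]{BT} H. Bass and J. Tate, \emph{The Milnor ring of a global field}, in Algebraic $K$-theory II, Lecture Notes in Math. 342 (1973), 349--446.

\bibitem[Bec]{Bec} K. J. Becher, \emph{Milnor $K$-groups and finite field extensions}, $K$-Theory 27 (2002), 245--252.

\bibitem[BV]{BV} P. Belmans and M. Van den Bergh, \emph{Division algebras of degree 5 are cyclic}, arXiv:2612.05994 (2026).

\bibitem[BH]{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.

\bibitem[GS]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

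\bibitem[Koi]{Koi} V. A. Koibaev, \emph{Transvections in subgroups of the general linear group containing a nonsplit maximal torus}, St. Petersburg Math. J. 21 (2010), 731--742.

\bibitem[Mat]{Mat} E. Matzri, \emph{All dihedral division algebras of degree five are cyclic}, Proc. Amer. Math. Soc. 136 (2008), 1925--1931.

\bibitem[Mer1]{Mer} A. S. Merkurjev, \emph{Brauer groups of fields}, Comm. Algebra 11 (1983), 2611--2624.

\bibitem[Mer2]{Mer2} A. S. Merkurjev, \emph{On the structure of the Brauer group of fields}, Math. USSR Izv. 27 (1986), 141--157.

\bibitem[MS]{MS} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Math. USSR Izv. 21 (1983), 307--340.

\bibitem[Roq]{Roq} P. Roquette, \emph{Principal ideal theorems for holomorphy rings in fields}, J. reine angew. Math. 262/263 (1973), 361--374.

\bibitem[Sus]{Sus} A. A. Suslin, \emph{$K_3$ of a field and the Bloch group}, Proc. Steklov Inst. Math. 183 (1991), 217--239.

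\bibitem[Vis]{Vis} U. Vishne, \emph{Galois cohomology of fields without roots of unity}, J. Algebra 279 (2004), 451--492.

\end{thebibliography}

\end{document}
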